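# The Parisi formula for negative moments and the lower tail of spin-glass free energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_N$ be the partition function of the Sherrington–Kirkpatrick model, or of any finite mixture of even $p$-spin Ising models. We compute $\lim_N(\lambda N)^{-1}\log\mathbb E Z_N^\lambda$ for every $\lambda<0$, at every temperature and external field. This settles, for these models, the negative half of a problem of Talagrand. We deduce the rate function for lower deviations of the free energy and of the ground-state energy. We also identify the threshold at which speed $N$ ends, and prove that deviations below it have probability at most $e^{-cN^2}$.

## 1. Introduction

For a random variable $Y$ put $\Lambda_Y(\lambda)=\lambda^{-1}\log\mathbb Ee^{\lambda Y}$, with $\Lambda_Y(0)=\mathbb EY$. Chen [C] proved that $\Lambda_Y$ is convex when $Y$ is a convex function of a Gaussian vector. Fernández-Unzueta, Melbourne and Palafox-Castillo [FMP] derived and sharpened this using Ehrhard's inequality. (The conjecture on conic intrinsic volumes recalled in [FMP] has since been proved by Fu and Wang [FW].)

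The new range in Chen's theorem is $\lambda<0$, which governs the lower tail. Its motivating example is the free energy of a spin glass. Talagrand [T2] posed the problem of computing $\Lambda$ in this example for every real $\lambda$, and solved it for $\lambda\ge0$. We solve it for $\lambda<0$.

### The model

Let $\xi(r)=\sum_p\beta_p^2r^p$ be a nonzero polynomial, with $\beta_p\ge0$ and only even $p\ge2$. Put $\theta(r)=r\xi'(r)-\xi(r)$ and $R(x,y)=x\cdot y/N$. For $x\in\mathbb R^N$ define
$$v(x)=\big(\beta_pN^{-(p-1)/2}x^{\otimes p}\big)_p\in\mathbb V=\bigoplus_p(\mathbb R^N)^{\otimes p}.$$
Then $\langle v(x),v(y)\rangle=N\xi(R(x,y))$. Let $g$ be a standard Gaussian vector in $\mathbb V$, and let $H(x)=\langle g,v(x)\rangle$. For $h\in\mathbb R$ set
$$Z_N=\sum_{\sigma\in\{\pm1\}^N}e^{H(\sigma)+h\mathbf 1\cdot\sigma},\qquad F_N=\log Z_N,\qquad \mathrm{GS}_N=\max_\sigma\,\big(H(\sigma)+h\mathbf 1\cdot\sigma\big).$$
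Both $F_N$ and $\mathrm{GS}_N$ are convex, $\sqrt{N\xi(1)}$-Lipschitz functions of $g$. The Sherrington–Kirkpatrick (SK) model is $\xi(r)=\beta_2^2r^2$.

For $\lambda<1$, let $\mathcal M_\lambda$ be the set of nondecreasing right-continuous functions $\zeta:[0,1]\to[\lambda,1]$ with $\zeta(1)=1$. Let $\Phi_\zeta$ solve
$$\partial_t\Phi=-\tfrac12\xi''(t)\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big),\qquad\Phi(1,x)=\log2\cosh x,\tag{1}$$
and define
$$\mathcal P_h(\zeta)=\Phi_\zeta(0,h)-\frac12\int_0^1t\xi''(t)\zeta(t)\,dt,\qquad \mathsf P_h(\lambda)=\min_{\zeta\in\mathcal M_\lambda}\mathcal P_h(\zeta).$$
Write $f_h=\mathsf P_h(0)$.

### Previous results

- The Parisi formula of Guerra [G] and Talagrand [T1] states that $F_N/N\to f_h$.
- For $0<\lambda<1$, Talagrand [T2] proved $\Lambda_{F_N}(\lambda)/N\to\mathsf P_h(\lambda)$. H.-B. Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat [CGKLM] extended this and found the rate function for *upper* deviations of $\mathrm{GS}_N$.
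- For $\lambda<0$ and $h=0$ the limit is $f_0$. This was conjectured by Dotsenko, Franz and Mézard. It follows from [T2] and [J], and [C] gives a quantitative proof.
- For $\lambda<0$ and $h\ne0$, the limit exists and is differentiable [C]. I know of no earlier formula for it that is valid at all temperatures.
- At $h=0$, Parisi and Rizzo [PR] predicted that lower deviations have speed $N^2$. Huang and Sellke [HS] proved such a bound for *spherical* models. For Ising spins it is described as expected in [CGKLM]. For spherical models in a field, see [DZ] for the quadratic case and [LFL] for replica predictions.

### New results

**Theorem 1.** For every $h\in\mathbb R$ and every $\lambda<0$,
$$\lim_{N\to\infty}\frac1{\lambda N}\log\mathbb EZ_N^\lambda=\mathsf P_h(\lambda).$$
Every minimizer equals $\lambda$ on some interval $[0,q)$ and is nonnegative on $[q,1]$.

**Theorem 2.** Let $h\in\mathbb R$, and recall that $f_0$ is the limiting free energy at *zero* field.

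(a) For $x>f_0$,
$$\lim_{N\to\infty}-\frac1N\log\mathbb P(F_N\le Nx)=\sup_{s>0}\,s\big(\mathsf P_h(-s)-x\big).$$
This number is finite, and it is positive exactly when $x<f_h$.

(b) For $x<f_0$ there is $c>0$ such that $\mathbb P(F_N\le Nx)\le e^{-cN^2}$ for large $N$. If $\beta_2>0$, this probability is also at least $e^{-CN^2}$ for some $C<\infty$.

For $\lambda\le0$, define $\mathsf P_h^\infty(\lambda)$ like $\mathsf P_h(\lambda)$, but with terminal condition $|x|$ and with an infimum over nondecreasing step functions $\zeta:[0,1)\to[\lambda,\infty)$.

**Theorem 3.** For $\lambda<0$ we have $\Lambda_{\mathrm{GS}_N}(\lambda)/N\to\mathsf P_h^\infty(\lambda)$. Theorem 2 holds with $\mathrm{GS}_N$ and $\mathsf P^\infty$ in place of $F_N$ and $\mathsf P$.

Together with [CGKLM], Theorem 3 determines the speed-$N$ large deviations of the ground-state energy on both sides. We do not treat odd $p$, and we do not identify a rate function at speed $N^2$.

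### Method

Guerra's interpolation gives the upper bound in Theorem 1. For the lower bound we must show that no change of the disorder lowers $F_N$ more cheaply than the formula predicts.

For every realization of $g$, we build a magnetization $m$ with a prescribed empirical law, using finitely many orthogonal steps. A Gaussian convexity inequality (Lemma 4) bounds the negative exponential moment of the energy gained at each step. These bounds telescope to the part of $\mathcal P_h$ on $[0,q)$. The part on $[q,1]$ is the generalized TAP correction at $m$, which concentrates faster than any exponential by a theorem of Chen, Panchenko and Subag [CPS].

That theorem and the Parisi formula are the only spin-glass results used without proof.

## 2. Gaussian tools

Throughout, $s>0$ and $\mathcal L[Y]=-s^{-1}\log\mathbb Ee^{-sY}$. The Gibbs principle states that
$$\log\int e^f\,d\gamma=\max_\rho\Big\{\int f\,d\rho-\mathrm{Ent}(\rho|\gamma)\Big\},$$
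with the maximum attained at $\rho\propto e^f\gamma$. Here $\mathrm{Ent}$ is relative entropy.

Cauchy–Schwarz gives the two bounds
$$\mathbb P(g\in A)\ge e^{-|u|^2}\,\mathbb P(g+u\in A)^2,\tag{2}$$
$$\mathbb E[e^{-sF_N}\mathbf 1_B]\le e^{CN}\,\mathbb P(B)^{1/2}.\tag{3}$$
For (3), bound $Z_N$ below by one of its terms. The constant $C$ depends only on $s,\xi,h$.

For $X\in\mathbb V$, let $\mathrm{Lip}(X)$ be the Lipschitz constant of $x\mapsto\langle X,v(x)\rangle$ on the ball $|x|\le\sqrt N$. If $X$ is random and $\mathbb Ee^{\langle X,u\rangle}\le e^{|u|^2/2}$ for all $u$, then
$$\mathbb P\big(\mathrm{Lip}(X)>K\sqrt N\big)\le e^{-c_0K^2N}\qquad(K\ge K_0),\tag{4}$$
where $c_0,K_0>0$ depend only on $\xi$. Indeed, $\mathrm{Lip}(X)\le\sum_pp\beta_p\|X_p\|$, where $\|X_p\|$ is the norm of $X_p$ as a multilinear form. This norm is at most twice the maximum over a product of $1/(2p)$-nets, which has at most $(1+4p)^{pN}$ points. A union bound gives (4).

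The next lemma is an "above the tangent" inequality, in the spirit of the form of Prékopa's theorem used by Cordero-Erausquin and Klartag [CK].

**Lemma 4.** Let $z\sim\gamma=N(0,aI_N)$ with $a>0$. Let $U:\mathbb R^N\to\mathbb R$ be $C^1$ and Lipschitz, and let $Z$ have law $\nu\propto e^{-sU}\gamma$. For every nonempty compact $D\subset\{|d|\le\sqrt N\}$,
$$\mathcal L\Big[\max_{d\in D}z\cdot d\Big]\ge\mathcal L[U(z)]+\mathbb E\big[Z\cdot\nabla U(Z)-U(Z)\big]-(\sqrt a+as)\sqrt{N\,\mathbb E\,\mathrm{dist}(\nabla U(Z),D)^2}.$$

*Proof.* Put $\Psi(z)=\max_{d\in D}z\cdot d$, and let $Y$ have law $\rho\propto e^{-s\Psi}\gamma$. Couple $Y$ and $Z$ optimally for the quadratic cost. Entropy relative to $\gamma$ is displacement convex [Mc], so the Gibbs principle gives, for $0<\varepsilon<1$,
$$\mathbb EU(Z)+\frac{\mathrm{Ent}(\nu|\gamma)}s\le\mathbb EU\big(Z+\varepsilon(Y-Z)\big)+\frac{(1-\varepsilon)\mathrm{Ent}(\nu|\gamma)+\varepsilon\,\mathrm{Ent}(\rho|\gamma)}s.$$
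Differentiating at $\varepsilon=0$ yields
$$\mathbb E\,Y\cdot\nabla U(Z)+\frac{\mathrm{Ent}(\rho|\gamma)}s\ge\mathbb E\,Z\cdot\nabla U(Z)+\frac{\mathrm{Ent}(\nu|\gamma)}s.$$
The two entropy terms equal $\mathcal L[\Psi(z)]-\mathbb E\Psi(Y)$ and $\mathcal L[U(z)]-\mathbb EU(Z)$. Moreover,
$$\Psi(Y)\ge Y\cdot\nabla U(Z)-|Y|\,\mathrm{dist}(\nabla U(Z),D).$$
Integration by parts gives $\mathbb E|Y|^2=aN-as\,\mathbb E\,Y\cdot\nabla\Psi(Y)$. Since $|\nabla\Psi|\le\sqrt N$, we get $(\mathbb E|Y|^2)^{1/2}\le(\sqrt a+as)\sqrt N$. Cauchy–Schwarz completes the proof. ∎

## 3. The Parisi functional with a signed order parameter

### Regularity

If $\zeta=c$ on $[t,t')$, equation (1) is solved by
$$\Phi(t,x)=\frac1c\log\mathbb E\exp\big(c\,\Phi(t',x+z)\big),\qquad z\sim N\big(0,\xi'(t')-\xi'(t)\big),\tag{5}$$
read as an expectation when $c=0$. This defines $\Phi_\zeta$ for step functions. The operation (5) preserves evenness and the bound $|\Phi_x|\le1$. It also preserves convexity, by Hölder's inequality for $c>0$ and by Prékopa's theorem for $c<0$.

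In the time variable $\tau=\xi'(t)\in[0,T]$, Duhamel's formula reads
$$\Phi(\tau)=P_{T-\tau}\Phi(T)+\frac12\int_\tau^T\zeta\,P_{r-\tau}\big(\Phi_x(r)^2\big)\,dr.$$
Here $P$ is the heat semigroup, and $\|\partial_xP_rf\|_\infty\le r^{-1/2}\|f\|_\infty$. Differentiate in $x$ and apply Gronwall's inequality with kernel $r^{-1/2}$, inductively in the order of the derivative. Since this kernel is locally in $L^{3/2}$, we obtain, for step functions in $\mathcal M_\lambda$,
$$\|\partial_x^{j+1}\Phi_\zeta\|_\infty\le C_j,\qquad\|\partial_x^j(\Phi_\zeta-\Phi_\eta)\|_\infty\le C_j\|\zeta-\eta\|_{L^3}\qquad(j\ge0).\tag{6}$$

Hence $\Phi_\zeta$ extends by continuity to all of $\mathcal M_\lambda$, with the same properties. It satisfies (1) in integrated form, Itô's formula applies to it and to its $x$-derivatives, and $\Phi_\zeta(t,x)-|x|$ is bounded. By Helly's theorem $\mathcal M_\lambda$ is compact in $L^3$, so the minimum defining $\mathsf P_h(\lambda)$ is attained.

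### Structure of minimizers

Fix $\lambda\le0$ and a minimizer $\zeta\in\mathcal M_\lambda$, and write $\Phi=\Phi_\zeta$. With $B$ a Brownian motion, define
$$dX_t=\xi''\zeta\,\Phi_x(t,X_t)\,dt+\sqrt{\xi''}\,dB_t,\qquad X_0=h,$$
$$M_t=\Phi_x(t,X_t),\qquad\Gamma(t)=\mathbb EM_t^2,\qquad e(t,x)=x\Phi_x(t,x)-\Phi(t,x).$$
The function $e$ is continuous. It is bounded, being the Legendre transform of $\Phi(t,\cdot)$ evaluated at a point of $[-1,1]$.

By Itô's formula, $M$ is a martingale, and $A(t)=\mathbb E\,\Phi_{xx}(t,X_t)^2$ satisfies
$$\Gamma'=\xi''A,\qquad A'=\xi''\,\mathbb E\big[(\Phi_{xxx}^2-2\zeta\Phi_{xx}^3)(t,X_t)\big]\quad\text{a.e.}\tag{7}$$
For $\zeta\ge0$, these identities and the first-order conditions below are standard; see [AC1, AC2].

**Lemma 5.** Let $q=\inf\{t:\zeta(t)>0\}$.

1. We have $q<1$, $\Gamma(q)=q$, and $\Gamma(t)>t$ on $[0,q)$. Also, $\Gamma$ is strictly increasing on $[0,q]$.
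2. We have $\zeta=\lambda$ on $[0,q)$ and $\zeta\ge0$ on $[q,1]$. If $h=0$, then $q=0$.
3. For every $\eta\in\mathcal M_0$, $\int_q^1\xi''(\eta-\zeta)(\Gamma(t)-t)\,dt\ge0$.

*Proof.* Let $\tilde\zeta\in\mathcal M_\lambda$ and $w=\Phi_{\tilde\zeta}-\Phi$. Itô's formula along $X$ gives
$$w(0,h)=\frac12\mathbb E\int_0^1\xi''\big[(\tilde\zeta-\zeta)(\partial_x\Phi_{\tilde\zeta})^2+\zeta w_x^2\big](t,X_t)\,dt.$$
Take $\tilde\zeta=\zeta+\varepsilon(\eta-\zeta)$ and let $\varepsilon\downarrow0$. By (6) and minimality,
$$\int_0^1\xi''(\eta-\zeta)(\Gamma(t)-t)\,dt\ge0\qquad(\eta\in\mathcal M_\lambda).\tag{8}$$

Write $\zeta(t)=\lambda+d\zeta([0,t])$. By (8) and Fubini's theorem, every point in the support of $d\zeta$ minimizes
$$G(t)=\int_t^1\xi''(r)(\Gamma(r)-r)\,dr$$
on $[0,1]$. Since $\Gamma(1)=\mathbb E\tanh^2X_1<1$, the point $1$ is not in the support. At a support point $t\in(0,1)$ we have $\Gamma(t)=t$ and $\Gamma'(t)\le1$. If $0$ is in the support, then $\Gamma(0)=0$. Because $\lambda\le0$, the point $q$ lies in the support. Thus $q<1$ and $\Gamma(q)=q$.

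Suppose $q>0$. On $(0,q)$ we have $\zeta\le0$ and $\Phi_{xx}\ge0$. The law of $X_t$ has full support by Girsanov's theorem. Also $\Phi_{xxx}(t,\cdot)\not\equiv0$, since $\Phi(t,x)-|x|$ is bounded. So $A'>0$ a.e. on $(0,q)$ by (7).

As $\xi''$ is positive and nondecreasing on $(0,1]$, the function $\Gamma'$ is strictly increasing on $[0,q]$. Hence $0<\Gamma'<1$ on $(0,q)$, which proves item 1.

In particular, $[0,q)$ contains no support point, so $\zeta=\lambda$ there. Right-continuity gives $\zeta\ge0$ on $[q,1]$. If $h=0$, evenness gives $\Gamma(0)=0$, which forces $q=0$. Item 3 is (8) applied to $\lambda\mathbf 1_{[0,q)}+\eta\mathbf 1_{[q,1]}$. ∎

## 4. The upper bound

This is Guerra's interpolation [G]; see also [T2]. We give the computation to show that the sign of $\zeta$ plays no role.

**Proposition 6.** For all $N$ and all $\lambda<1$, $\Lambda_{F_N}(\lambda)\le N\,\mathsf P_h(\lambda)$.

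*Proof.* By (6) it suffices to compare with a step function in $\mathcal M_\lambda$. Let it equal $\zeta_j$ on $[q_j,q_{j+1})$, where $0=q_0<\dots<q_{k+1}=1$. Set $\zeta_{-1}=\lambda$ and $\zeta_{k+1}=1$.

For $u\in[0,1]$, take independent centered Gaussian vectors $\omega_{-1},\dots,\omega_k$, indexed by $\{\pm1\}^N$, with covariances
$$C_{-1}=uN\xi(R),\qquad C_j=(1-u)N\big(\xi'(q_{j+1})-\xi'(q_j)\big)R\quad(j\ge0).$$
Define
$$Y_{k+1}(w)=\log\sum_\sigma e^{w_\sigma+h\mathbf 1\cdot\sigma},\qquad Y_j(w)=\zeta_j^{-1}\log\mathbb Ee^{\zeta_jY_{j+1}(w+\omega_j)},$$
and $\varphi(u)=Y_{-1}(0)/N$. Then $\varphi(1)=\Lambda_{F_N}(\lambda)/N$ and $\varphi(0)=\Phi_\zeta(0,h)$.

Evaluate $Y_j$ and its derivatives at $\omega_{-1}+\dots+\omega_{j-1}$. Let $\tilde{\mathbb E}$ denote expectation with density $\prod_je^{\zeta_j(Y_{j+1}-Y_j)}$. Each $\pi_j=\nabla Y_j$ is a probability vector. Differentiating the recursion twice gives, by downward induction,
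$$T_j:=\tilde{\mathbb E}\big[\nabla^2Y_{j+1}+\zeta_j\pi_{j+1}^{\otimes2}\big]=\tilde{\mathbb E}\Big[\operatorname{diag}\pi_{k+1}-\sum_{l=j+1}^{k+1}(\zeta_l-\zeta_{l-1})\pi_l^{\otimes2}\Big].$$
Gaussian integration by parts gives $2N\varphi'=\sum_j\langle\partial_uC_j,T_j\rangle$. That is,
$$2\varphi'=-\theta(1)-\sum_{l=0}^{k+1}(\zeta_l-\zeta_{l-1})\,\tilde{\mathbb E}\big\langle\xi(R)-\xi'(q_l)R,\ \pi_l^{\otimes2}\big\rangle.$$
By convexity, $\xi(R)-\xi'(q_l)R\ge-\theta(q_l)$. Summation by parts then gives $2\varphi'\le-\int_0^1t\xi''\zeta\,dt$. Integrate over $u$. ∎

## 5. The lower bound

Fix $\lambda=-s<0$, and keep the minimizer $\zeta$ and the notation of Section 3. For $m\in\mathbb R^N$, let $\mu_m=N^{-1}\sum_i\delta_{m_i}$. We write $W_2$ for the quadratic Wasserstein distance.

### 5.1 The free energy around a magnetization

For a probability measure $\mu$ on $[-1,1]$ with second moment $q_\mu$, define
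$$\mathrm{TAP}(\mu)=\inf_{\eta\in\mathcal M_0}\Big\{\int\inf_{x}\big(\Phi_\eta(q_\mu,x)-ax\big)\,\mu(da)-\frac12\int_{q_\mu}^1t\xi''\eta\,dt\Big\}.$$
The inner infimum is finite, concave and upper semicontinuous in $a\in[-1,1]$, hence continuous. By (1) and (6), it is also continuous in $(\eta,q_\mu)$, uniformly in $a$. By compactness, $\mathrm{TAP}$ is weakly continuous.

Let $B_n(m,\varepsilon,\delta)$ be the set of $n$-tuples of configurations such that
$$|R(\sigma^i,m)-R(m,m)|<\varepsilon\ \text{ for all }i,\qquad|R(\sigma^i,\sigma^j)-R(m,m)|<\delta\ \text{ for }i\ne j.$$

**Theorem ([CPS, Theorem 1]).** *Let $K,\tau>0$. If $\varepsilon,\delta$ are small enough and $n$ is large enough, then for large $N$ the following holds with probability greater than $1-e^{-KN}$. For all $m\in[-1,1]^N$,*
$$\Big|\frac1{nN}\log\sum_{B_n(m,\varepsilon,\delta)}e^{\sum_i(H(\sigma^i)-H(m))}-\mathrm{TAP}(\mu_m)\Big|<\tau.$$

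On $B_n(m,\varepsilon,\delta)$ we have $|n^{-1}\sum_i\sigma^i-m|^2\le N(n^{-1}+\delta+2\varepsilon)$, which controls the external field. Restricting the sum $Z_N^n$ to this set therefore gives the following. For all $K,\tau>0$ and large $N$, with probability at least $1-e^{-KN}$,
$$F_N\ge H(m)+h\mathbf 1\cdot m+N\,\mathrm{TAP}(\mu_m)-\tau N\qquad\text{for all }m\in[-1,1]^N.\tag{9}$$

**Lemma 7.** If $\mu$ is the law of $M_q$, then
$$\mathrm{TAP}(\mu)\ge-\mathbb E\,e(q,X_q)-\frac12\int_q^1t\xi''\zeta\,dt.$$

*Proof.* We use the stochastic control argument of [AC2]. By Lemma 5, $q_\mu=q$. For $\eta\in\mathcal M_0$ and $x\in\mathbb R$, put
$$Y_t=x+\int_q^t\xi''\eta M\,dr+\int_q^t\sqrt{\xi''}\,dB.$$
The drift of $\Phi_\eta(t,Y_t)$ is $\xi''\eta\,(M\partial_x\Phi_\eta-\frac12(\partial_x\Phi_\eta)^2)$, which is at most $\frac12\xi''\eta M^2$. By convexity, $\Phi(1,Y_1)\ge M_1Y_1-e(1,X_1)$.

Let $\mathbb E_q$ denote conditioning on the path up to time $q$. Since $M$ is a martingale, these two bounds give
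$$\Phi_\eta(q,x)-xM_q\ge\mathbb E_q\Big[M_1\int_q^1\sqrt{\xi''}\,dB-e(1,X_1)+\frac12\int_q^1\xi''\eta M^2\,dt\Big].$$
The right side does not depend on $x$. Equality holds when $\eta=\zeta$ on $[q,1]$ and $x=X_q$, because then $Y=X$. Therefore
$$\mathbb E\inf_x\big(\Phi_\eta(q,x)-xM_q\big)\ge-\mathbb E\,e(q,X_q)+\frac12\int_q^1\xi''(\eta-\zeta)\Gamma\,dt.$$
Subtract $\frac12\int_q^1t\xi''\eta\,dt$ and apply Lemma 5(3). ∎

If $q=0$, then $M_0=0$, and Lemma 7 gives $\mathrm{TAP}(\delta_0)\ge\mathcal P_h(\zeta)$. The lower bound in Theorem 1 then follows from (9) at $m=0$ and from (3), by taking $K$ large. **For the rest of this section assume $q>0$.**

### 5.2 One step

Set $t_0=0$ and $t_{j+1}=\Gamma(t_j)$. By Lemma 5, $t_j$ increases strictly to $q$. Put
$$\phi_j=\Phi(t_j,\cdot),\qquad a_j=\xi'(t_{j+1})-\xi'(t_j),\qquad e_j=\mathbb E\,e(t_j,X_{t_j}).$$
Let $\mu_j$ be the law of $M_{t_j}$. It has mean $M_0$ and second moment $t_{j+1}$.

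Since $\zeta=-s$ on $[0,q)$, formula (5) and Girsanov's theorem show that the transition kernel from $X_{t_j}$ to $X_{t_{j+1}}$ is
$$Q_j(x,dy)=e^{-s(\phi_{j+1}(y)-\phi_j(x))}\,N(x,a_j)(dy).$$
It preserves bounded continuous functions, and $Q_j\phi_{j+1}'=\phi_j'$.

**Lemma 8.** Fix $j$ and a sequence $\varepsilon_N\to0$. There is a sequence $\varepsilon_N'\to0$ with the following property for large $N$. Let $m\in\mathbb R^N$ satisfy $W_2(\mu_m,\mu_j)\le\varepsilon_N$, and let $S$ be a subspace of dimension at most $2j+1$. Then
$$D=\big\{d\perp S:\ |d|^2=N(t_{j+2}-t_{j+1}),\ \ W_2(\mu_{m+d},\mu_{j+1})\le\varepsilon_N'\big\}$$
is nonempty, and for $z\sim N(0,a_jI_N)$,
$$\frac1N\mathcal L\Big[\max_{d\in D}z\cdot d\Big]\ge e_{j+1}-e_j+\frac s2a_jt_{j+1}-\varepsilon_N'.$$

*Proof.* All error terms below are uniform in $m$ and $S$. Fix vectors $x\in\mathbb R^N$ whose empirical laws converge to the law of $X_{t_j}$, and put $b_i=\phi_j'(x_i)$. Then $W_2(\mu_b,\mu_j)\to0$. After permuting the coordinates of $x$, we may assume $|b-m|=o(\sqrt N)$.

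Let $X_i'\sim Q_j(x_i,\cdot)$ be independent, and put $M_i'=\phi_{j+1}'(X_i')$. Then $\mathbb EM_i'=b_i$ and $|M_i'|\le1$. By the law of large numbers, in probability,
$$W_2(\mu_{M'},\mu_{j+1})\to0,\qquad|M'-b|^2/N\to t_{j+2}-t_{j+1}>0.$$
By independence, the orthogonal projection $P_S$ satisfies $\mathbb E|P_S(M'-b)|^2\le2j+1$.

Project $M'-b$ onto $S^\perp$ and rescale it to the length required in $D$. With probability tending to one, this moves it by $o(\sqrt N)$. It also produces a point of $D$, provided $\varepsilon_N'\to0$ slowly enough. So $D\ne\emptyset$. The distance from $M'-b$ to $D$ is then always at most $3\sqrt N$, and hence
$$\mathbb E\,\mathrm{dist}(M'-b,D)^2=o(N).\tag{10}$$

Write $a=a_j$ and apply Lemma 4 with
$$U(z)=\sum_i\big[\phi_{j+1}(x_i+z_i-sab_i)-b_iz_i\big].$$
Completing the square shows that $x+Z-sab$ has the law of $X'$, and that
$$\mathcal L[U(z)]=\sum_i\big[\phi_j(x_i)-\tfrac12sab_i^2\big].$$
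Identify $x+Z-sab$ with $X'$. Then $\nabla U(Z)=M'-b$, and
$$Z\cdot\nabla U(Z)-U(Z)=\sum_i\big[e(t_{j+1},X_i')+(sab_i-x_i)M_i'\big].$$
The two main terms in Lemma 4 therefore add up to
$$\sum_i\big[\mathbb E\,e(t_{j+1},X_i')-e(t_j,x_i)+\tfrac12sab_i^2\big]=N\big(e_{j+1}-e_j+\tfrac s2a_jt_{j+1}+o(1)\big).$$
The error term is $o(N)$ by (10). Finally, enlarge $\varepsilon_N'$ if necessary; this only enlarges $D$. ∎

### 5.3 Exploring the disorder

Constructions by Gaussian conditioning and orthogonal increments go back to Bolthausen [B], Subag [Su] and Montanari [Mo]; see also Sellke [Se]. They concern typical disorder. Here the empirical law is imposed for every realization, and we bound a negative exponential moment.

Put
$$\alpha_j=\xi(t_{j+1})-\xi(t_j)-\xi'(t_j)(t_{j+1}-t_j).$$
Then $\alpha_j\to0$, and direct calculation gives
$$a_jt_{j+1}-\alpha_j=\theta(t_{j+1})-\theta(t_j).\tag{11}$$

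**Proposition 9.** For each fixed $k$ there is a random vector $m^k=m^k(g)$ such that $|m^k|\le\sqrt N$, $W_2(\mu_{m^k},\mu_k)\to0$ uniformly in $g$, and
$$\frac1N\mathcal L[H(m^k)]\ge e_k-e_0+\frac s2\theta(t_k)-\frac s2\alpha_k-o(1).$$

*Proof.* We construct orthogonal vectors $d^0,\dots,d^k$ whose partial sums $m^j$ satisfy $|m^j|^2=Nt_{j+1}$. Start with $m^{-1}=0$ and $m^0=d^0=M_0\mathbf 1$, so that $\mu_{m^0}=\mu_0$.

*An orthogonal decomposition.* Consider any such sequence, and let $S_j=\mathrm{span}(d^0,\dots,d^j)$. Writing $v'$ for the differential of $v$, define
$$r_j=v(m^j)-v(m^{j-1})-v'(m^{j-1})d^j,\qquad A_j=\big(v'(m^j)-v'(m^{j-1})\big)\big|_{S_j^\perp}.$$
Since $v(0)=0$ and $v'(0)=0$, telescoping gives
$$v(m^k)=\sum_{j=0}^kr_j+\sum_{0\le l<j\le k}A_ld^j.\tag{12}$$

Expand the tensor powers. The vector $r_j$ is a combination of products of $d^0,\dots,d^j$ in which $d^j$ occurs at least twice. The vector $A_ju$ is a combination of products in which $u$ occurs once, $d^j$ occurs at least once, and all other factors are among $d^0,\dots,d^j$.

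Now count the factors lying in $S_j^\perp$. There are none in $r_j$, exactly one in $A_ju$, and at least two in $r_l$ and $A_lu'$ for $l>j$. Hence
$$r_0,\ \operatorname{ran}A_0,\ r_1,\ \operatorname{ran}A_1,\ \dots$$
are mutually orthogonal. From $\langle v(x),v(y)\rangle=N\xi(R(x,y))$ we also get
$$|r_j|^2=N\alpha_j,\qquad|A_ju|^2=a_j|u|^2.$$

*The construction.* Given $d^0,\dots,d^j$, reveal $y_j=\langle g,r_j\rangle$ and then $z^j=A_j^*g\in S_j^\perp$. Let $D_j$ be the set of Lemma 8 for $m=m^j$ and
$$S=\mathrm{span}(d^0,\dots,d^j,z^0,\dots,z^{j-1}).$$
At each step, use as $\varepsilon_N$ the sequence $\varepsilon_N'$ from the previous step, starting from $\varepsilon_N=0$. Let $d^{j+1}$ be the lexicographically first maximizer of $z^j\cdot d$ over $D_j$. The claims on $|m^k|$ and $\mu_{m^k}$ hold by construction.

Each newly observed subspace of $\mathbb V$ is determined by the earlier observations and is orthogonal to the earlier subspaces. So, conditionally on the past, $y_j\sim N(0,N\alpha_j)$ and $z^j\sim N(0,a_jP_{S_j^\perp})$. The set $D_j\subset S_j^\perp$ is determined before $z^j$ is revealed. Thus Lemma 8 applies conditionally to $\max_{d\in D_j}z^j\cdot d$.

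Since $z^l\cdot d^j=0$ for $l\le j-2$, identity (12) becomes
$$H(m^k)=\sum_{j=0}^ky_j+\sum_{j=0}^{k-1}\max_{d\in D_j}z^j\cdot d.$$
Integrate $e^{-sH(m^k)}$ over the observations in reverse order. This gives
$$\frac1N\mathcal L[H(m^k)]\ge-\frac s2\sum_{j=0}^k\alpha_j+\sum_{j=0}^{k-1}\Big(e_{j+1}-e_j+\frac s2a_jt_{j+1}\Big)-o(1).$$
Now use (11). ∎

### 5.4 Proof of Theorem 1

Let $\bar m$ be the point of $[-1,1]^N$ nearest to $m^k$. Since $\mu_k$ is supported in $[-1,1]$, we have $|\bar m-m^k|=o(\sqrt N)$ and $\mu_{\bar m}\to\mu_k$, uniformly in $g$.

Apply (9) at $\bar m$, and use (4) and the continuity of $\mathrm{TAP}$. For any $K,\tau>0$, outside an event of probability at most $2e^{-KN}$,
$$F_N\ge H(m^k)+N\big(hM_0+\mathrm{TAP}(\mu_k)-\tau-o(1)\big).$$
By (3), the exceptional event contributes at most $2e^{(C-K/2)N}$ to $\mathbb Ee^{-sF_N}$. As $K$ and $\tau$ are arbitrary, Proposition 9 gives
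$$\liminf_N\frac{\mathcal L[F_N]}N\ge hM_0+\mathrm{TAP}(\mu_k)+e_k-e_0+\frac s2\theta(t_k)-\frac s2\alpha_k.$$

Let $k\to\infty$. Then $\mu_k$ tends to the law of $M_q$, and $e_k\to\mathbb E\,e(q,X_q)$. Also $e_0=hM_0-\Phi(0,h)$. By Lemma 7,
$$\liminf_N\frac{\mathcal L[F_N]}N\ge\Phi(0,h)+\frac s2\theta(q)-\frac12\int_q^1t\xi''\zeta\,dt=\mathcal P_h(\zeta).$$
The last equality holds because $\zeta=-s$ on $[0,q)$ and $\theta'=t\xi''$. Proposition 6 and Lemma 5 complete the proof. ∎

## 6. Speed $N^2$: proof of Theorem 2(b)

Since $H(-\sigma)=H(\sigma)$, we have $Z_N=\sum_\sigma e^{H(\sigma)}\cosh(h\mathbf 1\cdot\sigma)$. So it suffices to prove the upper bound when $h=0$, which we now assume.

As in the spherical argument of [HS], the idea is that a perturbation of $g$ of squared norm $cN^2$ acts essentially through a subspace of small proportional dimension. We show that the free energy can avoid every such subspace. For Ising spins we deduce this from the behaviour of small *positive* moments.

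Let $\zeta$ minimize $\mathcal P_0$ over $\mathcal M_0$. By Lemma 5, $\zeta>0$ on $(0,1]$. Hence $\|\max(\zeta,\lambda)-\zeta\|_{L^3}=o(\lambda)$ as $\lambda\downarrow0$, and (6) gives
$$\mathsf P_0(\lambda)\le f_0+o(\lambda)\qquad(\lambda\downarrow0).\tag{13}$$

**Lemma 10.** For all $\varepsilon,\delta>0$ there is $\kappa\in(0,1)$ such that, for large $N$, the following holds with probability at least $3/4$. For every subspace $V\subset\mathbb R^N$ with $\dim V\le\kappa N$,
$$\log\sum_{\sigma:\,|P_V\sigma|\le\delta\sqrt N}e^{H(\sigma)}\ge N(f_0-\varepsilon).$$

*Proof.* Let $g'$ be an independent copy of $g$, and let $g_t=\sqrt{1-t}\,g+\sqrt t\,g'$. By a union bound, we can fix $t=t(\varepsilon)>0$ such that, with probability tending to one,
$$\max_\sigma|\langle g_t-g,v(\sigma)\rangle|\le\varepsilon N/2.$$
Let $\kappa<\min(1,\varepsilon/4)$. By the Parisi formula, $F_N(g_t)\ge N(f_0-\kappa)$ with probability tending to one.

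Suppose the conclusion fails for infinitely many $N$. For large such $N$, there is a set $\mathcal B$ of values of $g$, of probability at least $1/8$, with two properties: some $V$ violates the inequality, and the two events above hold together with conditional probability at least $1/2$. Fix $g\in\mathcal B$ and such a $V$. On those two events, the configurations with $|P_V\sigma|>\delta\sqrt N$ carry at least half of $Z_N(g_t)$.

Take a $1/2$-net of the unit sphere of $V$ with at most $5^{\kappa N}$ points. Each of these configurations satisfies $\sigma\cdot w\ge\delta\sqrt N/2$ for some $w$ in the net. Put
$$F^w(g')=\log\sum_{\sigma:\,\sigma\cdot w\ge\delta\sqrt N/2}e^{\langle g_t,v(\sigma)\rangle}\le F_N(g_t).$$
By the pigeonhole principle, some $w$ satisfies
$$\mathbb P_{g'}\big(F^w\ge N(f_0-3\kappa)\big)\ge\tfrac12\,5^{-\kappa N}.$$
Gaussian concentration then gives $\mathbb E_{g'}F^w\ge N(f_0-C\sqrt\kappa)$, where $C$ depends only on $\xi$.

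For $a>0$, shifting $g'$ by $a\,v(\sqrt Nw)$ raises $F^w$ by at least $a\sqrt t\,N\xi(\delta/2)$. The shift has relative entropy $a^2N\xi(1)/2$. Apply the Gibbs principle and optimize over $a$. For $\lambda\in(0,1)$ we obtain
$$\frac1{\lambda N}\log\mathbb E_{g'}e^{\lambda F_N(g_t)}\ge f_0-C\sqrt\kappa+c_1\lambda,\qquad c_1=\frac{t\,\xi(\delta/2)^2}{2\xi(1)}.$$
Integrating over $g\in\mathcal B$ and using Proposition 6 gives
$$\mathsf P_0(\lambda)\ge f_0-C\sqrt\kappa+c_1\lambda.$$
The constant $c_1$ does not depend on $\kappa$. By (13), choose $\lambda$ with $\mathsf P_0(\lambda)<f_0+c_1\lambda/2$. Then choose $\kappa$ with $C\sqrt\kappa<c_1\lambda/2$. This is a contradiction. ∎

*The upper bound.* Write $x=f_0-3\varepsilon$. Put $\delta=\varepsilon/(4K_0)$, with $K_0$ from (4), and take $\kappa$ from Lemma 10. Choose $c>0$ with $\sqrt{8c\,\xi(1)/\kappa}\le\varepsilon/2$.

Suppose that, for some large $N$, the convex set $\mathcal K=\{F_N\le Nx\}$ has Gaussian measure at least $e^{-cN^2}$. Let $Y$ have the law of $g$ conditioned on $\mathcal K$. Talagrand's transport inequality [T3] gives a coupling with
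$$\mathbb E|Y-g|^2\le2\log\frac1{\mathbb P(g\in\mathcal K)}\le2cN^2.$$
In particular, $|\mathbb EY|\le\sqrt{2c}\,N$. By the Brascamp–Lieb inequality [BL], every exponential tilt of $Y$ has covariance at most the identity. So $Y-\mathbb EY$ satisfies the hypothesis of (4).

Sign changes of the coordinates of $\mathbb R^N$ act orthogonally on $\mathbb V$ and preserve $\mathcal K$. Hence $\langle\mathbb EY,v(\sigma)\rangle$ does not depend on $\sigma$. It therefore equals $\langle\mathbb EY,\bar v\rangle$, where $\bar v=2^{-N}\sum_\sigma v(\sigma)$. Since $\xi(r)\le\xi(1)r^2$ on $[-1,1]$, we have $|\bar v|^2\le\xi(1)$. Thus
$$|\langle\mathbb EY,v(\sigma)\rangle|\le\varepsilon N/2\qquad\text{for all }\sigma.\tag{14}$$

Put $\Delta=g-Y+\mathbb EY$, so that $\mathbb E|\Delta|^2\le2cN^2$. By Markov's inequality, (4) and Lemma 10, there is a realization in which $Y\in\mathcal K$, the conclusion of Lemma 10 holds for $g$, and
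$$|\Delta|^2\le8cN^2,\qquad\mathrm{Lip}(\Delta)\le2K_0\sqrt N.$$

View each component $\Delta_p$ as a linear map $\mathbb R^N\to(\mathbb R^N)^{\otimes(p-1)}$, and put $Q=\sum_p\Delta_p^*\Delta_p$. Then $\operatorname{tr}Q=|\Delta|^2$. By Cauchy–Schwarz,
$$|\langle\Delta,v(u)\rangle|\le\sqrt{\xi(1)\,u\cdot Qu}\qquad(|u|\le\sqrt N).$$
Let $V$ be spanned by the eigenvectors of $Q$ with eigenvalue greater than $8cN/\kappa$. Then $\dim V\le\kappa N$. If $|P_V\sigma|\le\delta\sqrt N$, comparing $\sigma$ with $P_{V^\perp}\sigma$ gives
$$|\langle\Delta,v(\sigma)\rangle|\le2K_0\delta N+N\sqrt{8c\,\xi(1)/\kappa}\le\varepsilon N.$$
Together with (14) and Lemma 10, this yields $F_N(Y)\ge N(f_0-\frac52\varepsilon)>Nx$. This contradicts $Y\in\mathcal K$.

*The lower bound.* Let $\beta_2>0$ and let $h$ be arbitrary. Subtracting $L\sqrt N$ from each diagonal entry of the quadratic component of $g$ lowers every $H(\sigma)$ by $\beta_2LN$. This shift has squared norm $L^2N^2$. Take $L$ large and apply (2). ∎

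## 7. The rate function and zero temperature

*Proof of Theorem 2(a).* The function $I_N(x)=-N^{-1}\log\mathbb P(F_N\le Nx)$ is nonnegative and nonincreasing. It is convex by Prékopa's theorem, because $F_N$ is convex in $g$.

Given $\varepsilon>0$, choose $L$ such that $hr-L\xi(r)\le\varepsilon$ on $[-1,1]$. Indicating the field by a superscript, we then have
$$F_N^{h}\big(g-Lv(\mathbf 1)\big)\le F_N^{0}(g)+\varepsilon N.$$
By (2) and the Parisi formula, $\limsup_NI_N(f_0+2\varepsilon)\le L^2\xi(1)$. Hence every subsequence has a further subsequence along which $I_N$ converges on $(f_0,\infty)$ to a finite, convex, nonincreasing function $J$.

We claim that
$$s\,\mathsf P_h(-s)=\inf_{x>f_0}\big(sx+J(x)\big)\qquad(s>0).\tag{15}$$
The inequality "$\le$" follows from Theorem 1 and Markov's inequality. For "$\ge$", put $x_i=f_0+(2i-1)\varepsilon$. Then
$$\mathbb Ee^{-sF_N}\le\mathbb E\big[e^{-sF_N}\mathbf 1_{\{F_N\le Nx_0\}}\big]+\sum_{i=1}^ne^{-N(sx_i-2s\varepsilon+I_N(x_i))}+e^{-sNx_n}.$$
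The first term is superexponentially small, by (3) and Theorem 2(b). Letting $N\to\infty$, then $n\to\infty$, then $\varepsilon\to0$ proves (15).

By (15), $J(x)\ge\sup_{s>0}s(\mathsf P_h(-s)-x)$. If $J$ has a subgradient $-s<0$ at $x$, this $s$ gives equality. Otherwise $x$ minimizes $J$. Then $J(x)=0$, because $J$ vanishes to the right of $f_h$, and equality follows by letting $s\downarrow0$.

So all subsequential limits agree with the stated formula. The limit is positive for $x<f_h$ by Gaussian concentration. It vanishes for $x\ge f_h$ because $\mathsf P_h(-s)\le f_h$. ∎

*Proof of Theorem 3.* Let $F_N^{(\beta)}$ and $\mathsf P^{(\beta)}$ refer to the model $(\beta^2\xi,\beta h)$. Then
$$\mathrm{GS}_N\le\beta^{-1}F_N^{(\beta)}\le\mathrm{GS}_N+\beta^{-1}N\log2.\tag{16}$$
If $\Phi$ solves (1) for this model, then $\beta^{-1}\Phi(t,\beta x)$ solves the equation for $\xi$ with order parameter $\beta\zeta$. Its terminal condition is within $\beta^{-1}\log2$ of $|x|$.

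The operation (5) is monotone and commutes with adding constants. So for $\lambda\le0$, the number $\beta^{-1}\mathsf P^{(\beta)}(\lambda/\beta)$ is within $\beta^{-1}\log2$ of the infimum defining $\mathsf P_h^\infty(\lambda)$, restricted to $\zeta\le\beta$. Apply Theorem 1, or the Parisi formula if $\lambda=0$, and let $\beta\to\infty$. This gives $\Lambda_{\mathrm{GS}_N}(\lambda)/N\to\mathsf P_h^\infty(\lambda)$.

The bound $e^{-cN^2}$ below $\mathsf P_0^\infty(0)$ follows from (16) and Theorem 2(b), applied at one sufficiently large $\beta$. The diagonal shift and the proof of Theorem 2(a) apply to $\mathrm{GS}_N$ without change. ∎

## References

- [AC1] A. Auffinger, W.-K. Chen, On properties of Parisi measures, *Probab. Theory Related Fields* 161 (2015).
- [AC2] A. Auffinger, W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).
- [B] E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model, *Comm. Math. Phys.* 325 (2014).
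- [BL] H. J. Brascamp, E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).
- [C] W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, arXiv:2311.08351.
- [CGKLM] H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine, J.-C. Mourrat, One-sided large deviations for the ground-state energy of spin glasses, arXiv:2603.06368.
- [CK] D. Cordero-Erausquin, B. Klartag, Moment measures, *J. Funct. Anal.* 268 (2015).
- [CPS] W.-K. Chen, D. Panchenko, E. Subag, The generalized TAP free energy, *Comm. Pure Appl. Math.* 76 (2023); arXiv:1812.05066.
- [DZ] A. Dembo, O. Zeitouni, Matrix optimization under random external fields, *J. Stat. Phys.* 159 (2015).
- [FMP] M. Fernández-Unzueta, J. Melbourne, G. Palafox-Castillo, On convex functions of Gaussian variables, arXiv:2510.06676.
- [FW] H. Fu, S. Wang, Log-concavity of conic intrinsic volumes, arXiv:2607.17278.
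- [G] F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).
- [HS] B. Huang, M. Sellke, A constructive proof of the spherical Parisi formula, preprint (2023).
- [J] A. Jagannath, Approximate ultrametricity for random measures and applications to spin glasses, *Comm. Pure Appl. Math.* 70 (2017).
- [LFL] B. Lacroix-A-Chez-Toine, Y. V. Fyodorov, P. Le Doussal, Replica-symmetry breaking transitions in the large deviations of the ground-state of a spherical spin-glass, arXiv:2306.11927.
- [Mc] R. J. McCann, A convexity principle for interacting gases, *Adv. Math.* 128 (1997).
- [Mo] A. Montanari, Optimization of the Sherrington–Kirkpatrick Hamiltonian, *FOCS* (2019).
- [PR] G. Parisi, T. Rizzo, Universality and deviations in disordered systems, arXiv:0901.1100.
- [Se] M. Sellke, Optimizing mean field spin glasses with external field, *Electron. J. Probab.* 29 (2024).
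- [Su] E. Subag, Following the ground states of full-RSB spherical spin glasses, *Comm. Pure Appl. Math.* 74 (2021).
- [T1] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).
- [T2] M. Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, *J. Stat. Phys.* 126 (2007).
- [T3] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).
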